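\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{ThmABC}{Theorem}
\renewcommand{\theThmABC}{\Alph{ThmABC}}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newtheorem{Example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\X}{\mathcal X}
\newcommand{\W}{\mathcal W}
\newcommand{\Z}{\mathcal Z}
\newcommand{\D}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Fp}{\mathfrak p}
\newcommand{\Fm}{\mathfrak m}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
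\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Perfect complexes on separated algebraic stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a separated algebraic stack with an affine coarse space, we show that
the comparison map from the Balmer spectrum of its perfect complexes to
the homogeneous spectrum of its cohomology is a homeomorphism. The
stabilisers can be arbitrary proper group schemes. Among stacks of finite
type over $\ZZ$, these are exactly the ones for which the conclusion holds
for every stack affine over them.
\end{abstract}

\maketitle
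\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\X$ be an algebraic stack with cohomology ring
$R_\X=H^*(\X,\OO_\X)$. Balmer's comparison map
\[
\rho_\X\colon\Spc(\Perf(\X))\to\Spec^h(R_\X)
\]
relates the prime thick tensor ideals of perfect complexes to the
homogeneous primes of $R_\X$. Lau \cite{Lau2} proved that $\rho_\X$ is a
homeomorphism when $\X$ has a finite locally free covering by an affine
scheme. This hypothesis forces the stabilisers to be finite. We show that
the covering need not be finite or flat, and that it can be replaced by an
intrinsic condition.

\begin{ThmABC}\label{Th:A}
Assume that the algebraic stack $\X$ satisfies one of the following.
\begin{enumerate}
\item[(a)] There is a proper surjective morphism of finite presentation
from an affine scheme to $\X$.
\item[(b)] $\X$ is separated and has a universal homeomorphism onto an
affine scheme.
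\end{enumerate}
Then $\rho_\X$ is a homeomorphism, and so is $\rho_{\X'}$ for every affine
morphism $\X'\to\X$.
\end{ThmABC}

Lau's hypothesis passes to all stacks affine over $\X$, so his theorem has
the same universal form. In this form, and for stacks of finite type over
$\ZZ$, Theorem \ref{Th:A} is optimal.

\begin{ThmABC}\label{Th:B}
For an algebraic stack $\X$ of finite type over $\ZZ$, the following
conditions are equivalent.
\begin{enumerate}
\item $\rho_{\X'}$ is a homeomorphism for every affine morphism
$\X'\to\X$.
\item $\rho_{\X'}$ is bijective for every affine morphism $\X'\to\X$ of
finite type.
\item $\X$ is separated, and $\X\to\Spec\Gamma(\X,\OO_\X)$ is a universal
homeomorphism.
\end{enumerate}
\end{ThmABC}

Over other bases, anti-affine groups give further stacks that satisfy (1);
see Remark \ref{Re:anti-affine}. We do not determine all of them.

\subsubsection*{Groupoids and examples}

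Condition (a) holds for the quotient of an affine scheme by a proper flat
groupoid of finite presentation, for instance for $[\Spec A/G]$ where $G$
is a proper flat group scheme of finite presentation over any ring.
Condition (b) holds for stacks with finite inertia and affine coarse
moduli space. It also holds for the stack of smooth curves of genus one
over $\ZZ$, by means of the $j$-invariant. Abelian varieties in the
stabilisers contribute primes in every characteristic: for an abelian
variety $A$ of dimension $g$, the spectrum of $\Perf(BA)$ consists of
$\mathbb P^{g-1}$ and one closed point. When the coarse space is a scheme
that is not affine, the spectrum is obtained by gluing
(Corollary \ref{Co:global}).

\subsubsection*{Related results}

The theorem of \cite{Lau2} contains the cases of finite group actions
\cite{Lau1} and of finite flat group schemes \cite{BBIKP}. Like these, our
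proof rests on the case of a finite group scheme over a field
\cite{FP,BIKP}. For tame stacks, and for concentrated stacks with the
Thomason condition, the spectrum is $|\X|$ by \cite{Hall,HR2}. These
results do not apply when a stabiliser is proper of positive dimension,
since the cohomological dimension is then infinite. The example $BA$ above
is an instance of a theorem of Dell'Ambrogio and Stanley \cite{DS}, which
we also use.

\subsubsection*{Finite generation of cohomology}

Most of the work goes into the following statement. It is due to
Friedlander and Suslin \cite{FS} for finite group schemes over a field, to
van der Kallen \cite{vdK} over a noetherian ring, and to Lau \cite{Lau2}
for finite flat groupoids.

\begin{ThmABC}\label{Th:C}
Let $\X$ be as in Theorem \ref{Th:A} and of finite type over a noetherian
ring $k$. Then $R_\X$ is a finitely generated $k$-algebra, and $H^*(\X,F)$
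is a finite $R_\X$-module for every coherent sheaf $F$.
\end{ThmABC}

The argument in \cite{Lau2} uses a presentation
$[\Spec S/\mathrm{GL}_d]$ and an integer that kills all higher cohomology.
In our setting neither need exist. Instead we use noetherian induction. We
cover $\X$ by the classifying stack of a proper flat group over a
projective alteration of the coarse space, in such a way that the covering
is generically split. The cohomology of this group defines a nef line
bundle. Fujita's vanishing theorem then bounds the $t$-power torsion of
$R_\X$ for a suitable function $t$, and this allows us to lift generators
from the divisor $t=0$. The principle that bounded torsion leads to finite
generation is borrowed from van der Kallen.

\subsubsection*{Passage to the fibers}

Given finite generation, we follow the strategy of \cite{Lau1,Lau2} and
compare the two spectra over each point of the coarse space. To lift
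classes from a fiber it suffices that the cohomology in odd degrees is
torsion. A residual gerbe is treated by descent from a finite subgroup of
its band in positive characteristic, and from the identity component in
characteristic zero.

\section{Preliminaries}

\subsection{Tensor triangular geometry}

Let $\mathcal T$ be a rigid tensor triangulated category and
$R=\End^*(\mathbf 1)$. We need four facts about
$\rho\colon\Spc(\mathcal T)\to\Spec^h(R)$.
\begin{enumerate}
\item[(T1)] The map $\rho$ is continuous and natural in $\mathcal T$, and
$\rho^{-1}(V(a))=\supp(\cone(a))$ for homogeneous $a\in R$. It is
surjective if $R$ is noetherian \cite[\S5 and Theorem 7.3]{Bal1}.
\item[(T2)] If $\End^*(M)$ is a noetherian $R$-module for all $M$ and
$\rho$ is bijective, then $\rho$ is a homeomorphism
\cite[Corollary 2.8]{Lau1}.
\item[(T3)] A tensor triangulated functor out of $\mathcal T$ that kills
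only tensor nilpotent morphisms, for example a faithful one, induces a
surjection on spectra \cite{Bal2}.
\item[(T4)] For a multiplicative set $S\subseteq R^0$, the space
$\Spc(S^{-1}\mathcal T)$ is the part of $\Spc(\mathcal T)$ lying over
$\Spec(S^{-1}R^0)$ \cite[Theorem 5.4]{Bal1}.
\end{enumerate}
We write $R^{\ev}$ for the even part of $R$ and identify $\Spec^h(R)$ with
$\Spec^h(R^{\ev})$.

\subsection{Algebraic stacks}

As in \cite{LMB}, the diagonal of an algebraic stack is quasi-compact and
separated. We abbreviate $\Gamma(\X)=\Gamma(\X,\OO_\X)$. Flat base change,
and the projection formula for representable morphisms, are used freely;
see \cite{HR1}. A stack with a proper surjection from a separated scheme
is separated. We also need the following results.
\begin{enumerate}
\item[(S1)] A separated stack of finite type over a noetherian ring $k$
receives a proper surjection from a quasi-projective $k$-scheme. Higher
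direct images of coherent sheaves under proper morphisms of noetherian
stacks are coherent \cite{Ols1}.
\item[(S2)] If $\X$ is proper over a noetherian ring, then
$\X\to\Spec\Gamma(\X)$ is surjective with geometrically connected fibers
\cite[\S11]{Ols2}.
\item[(S3)] A quasi-compact separated stack is a cofiltered limit, with
affine transition maps, of separated stacks of finite type over $\ZZ$. If
such a limit is affine, its terms are eventually affine. If a cofiltered
limit of finitely presented schemes over a ring along closed immersions is
proper, its terms are eventually proper. See \cite[Theorem A]{Rydh2} and
\cite[Theorem C]{Rydh1}.
\item[(S4)] Let $P$ be projective over a noetherian ring, $M$ an ample line
bundle and $F$ a coherent sheaf on $P$. For $m\gg0$ we have
$H^i(P,F\otimes M^m\otimes L)=0$ for all $i>0$ and all nef line bundles
$L$ \cite[Theorem 1.5]{Keeler}. Here nef means of non-negative degree on
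every curve in a closed fiber.
\end{enumerate}
A reduced stack with exactly one point is called \emph{residual}. It is a
gerbe over a field; see \cite[\S7]{Lau2}.

\subsection{Topologically finite stacks}

\begin{Defn}
A stack $\X$ is \emph{topologically finite} over a noetherian ring $k$ if
it is proper over $k$ and the map $|\X|\to\Spec k$ has finite fibers. We
omit $k$ when its choice does not matter.
\end{Defn}

\begin{Lemma}\label{Le:top-finite}
Topological finiteness is preserved by noetherian base change and by
passage to stacks that are finite over $\X$. If $\X$ is topologically
finite over $k$, then $\Gamma(\X)$ is finite over $k$, and
$\X\to\Spec\Gamma(\X)$ is a proper universal homeomorphism.
\end{Lemma}

\begin{proof}
Let $\Z$ be separated and of finite type over a field $K$, with $|\Z|$
finite. Every point is locally closed, hence is the image of some
$\Spec L\to\Z$ with $L/K$ finite. Therefore $|\Z|$ remains finite after
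any extension of $K$. It is also discrete, because $\Spec L\to\Z$ is
proper. This gives the first assertion, and the second follows by (S1)
and (S2).
\end{proof}

\section{Proper groups}

This section provides the subgroups of stabilisers through which we will
study cohomology.

\subsection{Abelian schemes}

The following computation is standard.

\begin{Lemma}\label{Le:BA}
Let $A$ be an abelian scheme over a noetherian ring $k$, and
$P=H^1(A,\OO_A)$. Every coherent sheaf on $BA$ is the pull-back of a
finite $k$-module $M$, and its cohomology is $\Sym(P)\otimes M$, where $P$
has degree $2$. In particular $R_{BA}=\Sym(P)$.
\end{Lemma}

\begin{proof}
The cohomology $H^*(A,\OO_A)$ is the exterior algebra on the projective
module $P$, the elements of $P$ are primitive, and its formation commutes
with base change. Since $H^0(A,\OO_A\otimes M)=M$, every action of $A$ on
$M$ is trivial. The descent spectral sequence of $\Spec k\to BA$ is
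multiplicative, and its first page $H^j(A^i,\OO)\otimes M$ is the cobar
complex of the exterior coalgebra. By Koszul duality the second page is
$\Sym^i(P)\otimes M$ in bidegree $(i,i)$ and is zero elsewhere.
\end{proof}

\subsection{Split coverings of gerbes}

We call a morphism $g\colon\W\to\X$ \emph{split} if
$\OO_\X\to Rg_*\OO_\W$ has a retraction in the derived category. Split
morphisms are closed under composition.

\begin{Lemma}\label{Le:split}
Let $\X$ be residual and proper over a field $K$, and let
$\xi\colon\Spec L\to\X$ be a point with $L/K$ finite. There is a closed
subgroup $H\subseteq\Aut(\xi)$ such that $BH\to\X$ is representable,
proper, flat and split, where $H$ is finite in positive characteristic and
is an abelian variety in characteristic zero. These properties persist
after a finite extension of $L$.
\end{Lemma}

\begin{proof}
Put $G=\Aut(\xi)$. If $\X$ is a gerbe over $\kappa$, then
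$BG=\X\otimes_\kappa L$. Base change along a finite field extension is
finite, flat and split. For every closed subgroup $H$, the morphism
$BH\to BG$ is representable, proper and flat. So it suffices to make this
morphism split.

By the affinisation theorem (see \cite{Bri1}), the proper group $G$ has a
normal abelian subvariety $A$ with finite quotient. In characteristic zero
we take $H=A$ and use the trace of the finite \'etale morphism $BA\to BG$.

In characteristic $p$, there is a finite subgroup $H_0$ with $G=AH_0$ by
\cite[Theorem 1.1]{Bri3}. Let $D_r\subseteq A$ be the inverse image of
$A\cap H_0$ under $p^r$. It is normalised by $H_0$, so $H_r=D_rH_0$ is a
finite subgroup. We have $G/H_r=A/D_r\cong A/D_0$, and under these
isomorphisms $G/H_r\to G/H_{r+1}$ is multiplication by $p$.

Let $E_r$ be the derived direct image of $\OO_{BH_r}$ on $BG$. Its
underlying complex is $R\Gamma(G/H_r,\OO)$, so it lies in degrees $[0,n]$
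with $n=\dim A$, and $\HH^0(E_r)=\OO_{BG}$. Multiplication by $p$ kills
$H^{>0}(A/D_0,\OO)$. Hence $\tau_{\ge1}E_{r+1}\to\tau_{\ge1}E_r$ is zero
on cohomology sheaves. A composite of $n$ such maps between complexes in
degrees $[1,n]$ vanishes, by induction on $n$; this device is taken from
\cite{Bhatt}. Thus $E_n\to E_0$ factors through $\OO_{BG}\to E_0$. The
resulting map $E_n\to\OO_{BG}$ is the identity on $\HH^0$, so we can take
$H=H_n$.
\end{proof}

\subsection{Flat models}

By an \emph{alteration} we mean a projective, surjective, generically
finite morphism of integral schemes. Over a discrete valuation ring,
structure results related to the next proposition appear in
\cite[\S5]{DN}.

\begin{Prop}\label{Pr:model}
Let $I$ be a proper group algebraic space over an integral noetherian
scheme $T$, and let $H$ be a closed subgroup of its generic fiber. Assume
that $H$ is finite, or that $H$ is an abelian variety over a field of
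characteristic zero. After an alteration of $T$, the schematic closure $G$
of $H$ in $I$ is a flat subgroup, which is finite in the first case and is
Zariski locally a closed subgroup of an abelian scheme in the second.
\end{Prop}

\begin{proof}
After a blow-up, $G$ is flat by \cite{RG}. It is then a subgroup, its
fibers have constant dimension, and it commutes with further alterations.
This settles the finite case. In the second case $G$ is commutative, and
we proceed in four steps.

\emph{Step 1. We can assume that $H$ extends to an abelian scheme $A$.}
Choose a polarisation of $H$. The moduli stack of polarised abelian
schemes of this dimension and degree is separated and of finite type over
$\ZZ$. Let $M$ be a proper covering of it by a quasi-projective scheme, as
in (S1). After an alteration, $H$ comes from a rational map from $T$ to
$M$. It suffices to show that the closure of its graph is proper over $T$.

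Let $V$ be a discrete valuation ring of the function field with a centre
on $T$, and let $\ell$ be a prime invertible in $V$. Multiplication by
$\ell^n$ on $G_V$ is proper and fiberwise \'etale, so its kernel is finite
\'etale. By the N\'eron--Ogg--Shafarevich criterion \cite[\S7.4]{BLR}, $H$
has good reduction over $V$. The polarisation extends as well, and the
resulting $V$-point of the moduli stack lifts to $M$. This verifies the
valuative criterion.

\emph{Step 2. The identity of $H$ extends to $u\colon A\to G$.}
After another blow-up, the closure $G'\subseteq A\times_TG$ of the
diagonal of $H$ is flat. The homomorphism $G'\to A$ is surjective. A
surjective homomorphism onto a smooth group over a field is flat, so
$G'\to A$ is flat by the fiberwise criterion. Its kernel is flat and
generically trivial, hence trivial. So $G'\cong A$, which gives $u$.

The morphism $u$ is schematically dominant and surjective, and it is
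finite because the fibers of $A$ and $G$ have equal dimension. Over
$T_\QQ$ the fibers of $G$ are smooth, so there $u$ is an isomorphism by
the argument just given. Hence $c\,u_*\OO_A\subseteq\OO_G$ for some
integer $c\ge1$.

\emph{Step 3. There are $n\ge1$ and $v\colon G\to A$ with $vu=n$.}
We first construct $v$ modulo a prime power $p^e$. Let $N\ge1$ kill all
geometric points of $\ker(u)$. Then $N\colon A\to A$ is constant on the
geometric fibers of $u$. Morphisms of perfect schemes descend along finite
surjections \cite[Theorem 4.1]{BS}. Applying this \'etale locally on $G$,
we see that modulo $p$ the composite of $N$ with some relative Frobenius
$A\to A^{(p^r)}$ factors through $u$. Composition with the Verschiebung
gives $v_1\colon G\to A$ modulo $p$ with $v_1u=p^rN$.

Since $A$ is smooth, $v_1$ lifts locally modulo $p^e$. A point of $A$ over
a $\ZZ/p^e$-algebra that vanishes modulo $p$ is killed by $p^{e-1}$. So,
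as in Drinfeld's rigidity lemma, the local lifts glue after multiplication
by $p^{e-1}$, and they give $v_e$ with $v_eu=p^{r+e-1}N$.

Combining the prime powers in $c$, we find $n\ge1$ such that
$n\colon A\to A$ factors through $u$ modulo $c$. The sheaf
$J=c\,u_*\OO_A$ is an ideal of both $\OO_G$ and $u_*\OO_A$, and
\[
\OO_G=u_*\OO_A\times_{u_*\OO_A/J}\OO_G/J.
\]
Thus $G$ is, \'etale locally, the pushout of $A$ and $V(J)$ along
$A\otimes\ZZ/c$ \cite{Ferrand}. So $n$ factors through $u$ locally on $G$.
These factorisations are unique and therefore glue.

\emph{Step 4. The embedding.}
The morphism $v$ is a homomorphism, since this holds generically. It is
surjective and hence flat, so its kernel $K$ is finite and flat. By
Raynaud's theorem \cite[Th\'eor\`eme 3.1.1]{BBM}, $K$ embeds Zariski
locally in an abelian scheme $A'$. The pushout $(G\times A')/K$ contains
$G$ as a closed subgroup. It is an extension of $A$ by $A'$, hence an
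abelian scheme.
\end{proof}

\section{Lifting cohomology classes}

In this section we adapt the lifting arguments of \cite[\S9]{Lau2}. The
next lemma takes the place of the annihilation of all higher cohomology by
an integer.

\begin{Lemma}\label{Le:odd}
Let $\X$ be topologically finite, $F$ coherent, and $i$ odd. Then
$H^i(\X,F)$ is killed by a positive integer.
\end{Lemma}

\begin{proof}
This group is a finite module over $k=\Gamma(\X)$. After localisation it
suffices to show that it vanishes when $(k,\Fm)$ is a local $\QQ$-algebra.
For sheaves on the reduced closed fiber this follows from Lemmas
\ref{Le:split} and \ref{Le:BA}, since $H^i(F)$ is a direct summand of the
cohomology of the pull-back to $BH$. Hence it holds whenever a power of
$\Fm$ kills $F$.

In general we use induction on the dimension of the support in
$|\X|=\Spec k$. We can divide $F$ by its $\Fm$-power torsion. Prime
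avoidance then gives an $F$-regular element $t\in\Fm$, and
$H^i(F)/t\subseteq H^i(F/tF)=0$. Nakayama's lemma finishes the proof.
\end{proof}

\begin{Defn}
A closed immersion $\X'\to\X$ has \emph{property L} if every homogeneous
element of $R^{\ev}_{\X'}$ has a positive power in the image of $R_\X$.
\end{Defn}

Such immersions are closed under composition, and they induce injective
maps $\Spec^h(R_{\X'})\to\Spec^h(R_\X)$.

\begin{Lemma}\label{Le:lift-nil}
A closed immersion $\X'\to\X$ of noetherian stacks has property L if its
ideal $N$ has square zero and $\X'$ is topologically finite. In
particular, every nilpotent closed immersion into a topologically finite
stack has property L.
\end{Lemma}

\begin{proof}
On a smooth affine hypercovering of $\X$, the sequence
$N\to\OO_\X\to\OO_{\X'}$ gives a square zero extension of dg algebras. So
the connecting map $\delta\colon R_{\X'}\to H^{*+1}(\X',N)$ is a
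derivation. If $a$ has even degree, some $m\ge1$ kills $\delta(a)$ by
Lemma \ref{Le:odd}. Then $\delta(a^m)=ma^{m-1}\delta(a)=0$.
\end{proof}

\begin{Lemma}\label{Le:lift-t}
Let $\X$ be topologically finite, and let $t\in\Gamma(\X)$ be
$\OO_\X$-regular. Every element of $\Gamma(V(t))$ has a positive power
that lifts to $\X$. If one power of $t$ kills all $t$-power torsion of
$R_\X$, then $V(t)\to\X$ has property L.
\end{Lemma}

\begin{proof}
Let $t^e$ kill the $t$-power torsion of $R_\X$. For the first assertion we
require this only of the finite $\Gamma(\X)$-module $H^1(\X,\OO_\X)$. Let
$\delta_j\colon R_{V(t^j)}\to R_\X$ be the connecting map; its image is
killed by $t^j$. By Lemma \ref{Le:lift-nil}, a power $a^m$ of a given even
class lifts to a class $b$ on $V(t^{e+1})$. Then
$\delta_1(a^m)=t^e\delta_{e+1}(b)=0$.
\end{proof}

\section{Finite generation of cohomology}

\subsection{The property F}

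\begin{Defn}
A noetherian stack $\X$ has \emph{property F} if $H^*(\X,F)$ is a
noetherian $R_\X^{\ev}$-module for every coherent sheaf $F$.
\end{Defn}

The same then holds for bounded complexes with coherent cohomology, and
the graded ring $R_\X$ is finitely generated over $\Gamma(\X)$.

\begin{Lemma}\label{Le:F}
Let $g\colon\W\to\X$ be a representable morphism of noetherian stacks.
\begin{enumerate}
\item If $g$ is proper and $\X$ has property F, then $\W$ has property F,
and $R_\W$ is finite over $R_\X^{\ev}$.
\item If $g$ is flat and split and $\W$ has property F, then so has $\X$.
\item If $\X$ has property F and $\W$ is the closed substack defined by an
ideal $\mathfrak a\subseteq\Gamma(\X)$, the image of
$\Spec R_\W^{\ev}\to\Spec R_\X^{\ev}$ is $V(\mathfrak a)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) holds because $Rg_*F$ is bounded with coherent cohomology.

(2) By the projection formula, a retraction $r\colon Rg_*\OO_\W\to\OO_\X$
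induces a map $r_F\colon H^*(\W,g^*F)\to H^*(\X,F)$ with
$r_F(b\cdot g^*m)=r(b)m$. Thus a submodule $M$ of $H^*(\X,F)$ is recovered
from $R_\W^{\ev}\cdot g^*M$ by applying $r_F$. So ascending chains
stabilise.

(3) Let $K_j$ be the Koszul complex on the first $j$ of a set of
generators $a_1,\dots,a_n$ of $\mathfrak a$. The $R_\X^{\ev}$-modules
$H^*(K_j)$ are finite, and $H^*(K_{j-1})/a_j\subseteq H^*(K_j)$. By
Nakayama's lemma the support of $H^*(K_n)$ contains $V(\mathfrak a)$. The
cohomology sheaves of $K_n$ are $\OO_\W$-modules, so this support lies in
the support of $R_\W^{\ev}$, which is the image in question by (1).
\end{proof}

\begin{Example}\label{Ex:F}
Let $G$ be a flat group scheme over a noetherian ring. If $G$ is finite,
then $BG$ has property F by \cite{vdK}; see also \cite[\S6]{Lau2}. If $G$
is a closed subgroup of an abelian scheme $A$, then $BG$ has property F by
Lemma \ref{Le:BA} and Lemma \ref{Le:F}(1), applied to $BG\to BA$.
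\end{Example}

\subsection{A uniform annihilator}

Let $Q(k)$ denote the total ring of fractions of $k$.

\begin{Prop}\label{Pr:Fujita}
Let $\X$ be proper over a reduced noetherian ring $k$, and assume that its
closed fibers have property F. Let $T$ be a projective $k$-scheme which is
finite over $Q(k)$ after base change, and let $G$ be a proper flat group
algebraic space over $T$. Assume that $BG$ has property F over each member
of an affine open covering of $T$, and that there is a representable
$k$-morphism $BG\to\X$. Put $\HH^n=R^nq_*\OO_{BG}$, where
$q\colon BG\to T$.

Then one non-zero-divisor of $k$ kills $H^i(T,\HH^n)$ for all $i>0$ and
all $n$.
\end{Prop}

\begin{proof}
The $\OO_T$-algebra $\bigoplus\HH^n$ is of finite type. Choose an even
$d>0$ such that $\bigoplus_n\HH^{dn}$ is generated by $\HH^d$. Let
$\pi\colon P\to T$ be its $\Proj$, and let $L=\OO_P(1)$. We claim that $L$
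is nef.

For a closed subscheme $Z\subseteq T$, define $P_Z$ in the same way from
the cohomology of $BG_Z$, with the same $d$. For closed subschemes
$Z'\subseteq Z$, parts (1) and (3) of Lemma \ref{Le:F} give a finite
surjective morphism
\begin{equation}\label{Eq:PZ}
P_{Z'}\to P_Z\times_ZZ'.
\end{equation}
Let $s\in\Spec k$ be closed and $Z=T_s$. Choose classes
$\zeta_1,\dots,\zeta_r\in R_{\X_s}$ of a common degree $dn>0$ such that
$R_{\X_s}$ is finite over $\kappa(s)[\zeta_1,\dots,\zeta_r]$. They define
sections of the pull-back of $L^n$ to $P_Z$. For a closed point
$\tau\in Z$, the morphism $BG_\tau\to\X_s$ is representable and proper.
Hence $R_{BG_\tau}$ is finite over $\kappa(s)[\zeta_1,\dots,\zeta_r]$, and
the sections have no common zero on $P_\tau$. By \eqref{Eq:PZ} they have
no common zero on $P_Z$. Since $P_Z\to P\times_TZ$ is finite and
surjective, the claim follows.

Choose a line bundle $N$ on $T$ such that $L\otimes\pi^*N$ is ample. For
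$0\le j<d$, let $F_j$ be the coherent sheaf on $P$ attached to
$\bigoplus_n\HH^{dn+j}$. For large $n$ we have
$R\pi_*(F_j\otimes L^n)=\HH^{dn+j}$. By (S4) there is an $m$ such that
\[
H^i(T,\HH^{dn+j}\otimes N^m)
=H^i\bigl(P,F_j\otimes(L\otimes\pi^*N)^m\otimes L^{n-m}\bigr)=0
\]
for all $i>0$, all $j$, and all large $n$.

The bundle $N^m$ is trivial on the artinian scheme $T\otimes Q(k)$.
Clearing denominators gives maps $\OO_T\to N^m\to\OO_T$ whose composite is
a non-zero-divisor of $k$. This element kills $H^i(T,\HH^n)$ for $i>0$ and
large $n$. Only finitely many nonzero groups remain, and they are finite
$k$-modules that vanish over $Q(k)$.
\end{proof}

\subsection{Noetherian induction}

\begin{Thm}\label{Th:F}
Every topologically finite stack $\X$ has property F.
\end{Thm}

\begin{proof}
By noetherian induction we assume this for all closed substacks other than
$\X$. Let $k=\Gamma(\X)$, so that $|\X|=\Spec k$.

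Suppose that $\X$ is not reduced. By Lemma \ref{Le:lift-nil}, the ring
$R^{\ev}_{\X_{\mathrm{red}}}$ is finite over a finitely generated
$k$-subalgebra $S\subseteq R_\X^{\ev}$. Every coherent sheaf on $\X$ is an
iterated extension of sheaves on $\X_{\mathrm{red}}$, so its cohomology is
finite over $S$.

Now let $\X$ be reduced. If $k$ is a field, we conclude by Lemma
\ref{Le:split}, Example \ref{Ex:F} and Lemma \ref{Le:F}(2). Otherwise the
closed fibers of $\X$ have property F by induction, and we argue in three
steps.

\emph{Step 1. A generically split covering.}
Choose a proper surjection $Y\to\X$ with $Y$ projective over $k$. Let $K$
be the residue field of a minimal prime of $k$. The stack $\X_K$ is
residual. Let $T_K$ be the closure in $Y$ of a closed point $\xi$ of
$Y_K$. The automorphism group $I$ of $T_K\to\X$ is proper over $T_K$, and
Lemma \ref{Le:split} provides a subgroup $H$ of its generic fiber. We
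alter $T_K$ according to Proposition \ref{Pr:model}.

Let $T$ be the disjoint union of the resulting schemes, and let $G$ be the
resulting flat group over $T$. The inclusion $G\subseteq I$ defines a
representable morphism
\[
g\colon\W=BG\to\X.
\]
It is proper, because $\W$ is proper over $k$ and $\X$ is separated. Over
$Q(k)$ it is flat and split. Hence there is a non-zero-divisor $t\in k$
with the following properties.
\begin{enumerate}
\item[(i)] Multiplication by $t$ on $\OO_\X$ factors through
$\OO_\X\to Rg_*\OO_\W$.
\item[(ii)] Over $k[1/t]$, the morphism $g$ is flat and $\W$ has
property F.
\item[(iii)] $t$ kills $H^i(T,\HH^n)$ for all $i>0$ and all $n$.
\end{enumerate}
For (i), the complex $Rg_*\OO_\W$ is bounded with coherent cohomology, so
we can clear the denominator of a generic retraction. For (ii), choose a
dense affine open subscheme of $T$ on whose components Example \ref{Ex:F}
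applies. Its complement and the non-flat locus of $g$ have nowhere dense
closed images in $\Spec k$, and we let $t$ vanish on them. Finally, (iii)
is Proposition \ref{Pr:Fujita}.

\emph{Step 2. The $t$-power torsion of $R_\X$ is bounded.}
By (i), $t$ kills the kernel of $R_\X\to R_\W$. By (iii) and the Leray
spectral sequence, a power of $t$ kills the kernel of
$R_\W\to\bigoplus_nH^0(T,\HH^n)$. The last ring embeds in a finite product
of noetherian rings $R_{BG_U}$ with $U\subseteq T$ affine open. So its
$t$-power torsion is bounded, and the same follows for $R_\X$.

\emph{Step 3. Conclusion.}
The element $t$ is $\OO_\X$-regular, since $\X$ is reduced and $t$
vanishes at no generic point. The stack $V(t)$ has property F by
induction, and $V(t)\to\X$ has property L by Step 2 and Lemma
\ref{Le:lift-t}. The stack $\X[1/t]$ has property F by (i), (ii) and Lemma
\ref{Le:F}(2). Hence there is a finitely generated graded $k$-subalgebra
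$S\subseteq R_\X^{\ev}$ such that $R_{V(t)}^{\ev}$ is finite over $S$ and
$S[1/t]=R_\X^{\ev}[1/t]$.

We claim that $M=H^*(\X,F)$ is finite over $S$ for every coherent $F$.
This is clear if a power of $t$ kills $F$, so we can assume that $t$ is
$F$-regular. Then $M/tM\subseteq H^*(\X,F/tF)$ is finite over $S$, and
$M[1/t]$ is finite over $S[1/t]$. Choose a finite graded $S$-submodule
$M'\subseteq M$ that generates both. Each graded piece of $M/M'$ is a
finite $k$-module on which $t$ is surjective and locally nilpotent. Thus
$M=M'$.
\end{proof}

\section{Comparison map in the topologically finite case}

By Theorem \ref{Th:F}, (T1) and (T2), the comparison map of a
topologically finite stack is surjective, and it is a homeomorphism as
soon as it is injective. In this section we prove injectivity.

\subsection{Residual stacks}

\begin{Prop}\label{Pr:residual}
If $\X$ is residual and proper over a field, then $\rho_\X$ is a
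homeomorphism.
\end{Prop}

\begin{proof}
Let $g\colon\W=BH\to\X$ be as in Lemma \ref{Le:split}. The map $\rho_\W$
is a homeomorphism. For finite $H$ this is the theorem of \cite{FP,BIKP};
see \cite[\S8]{Lau2}. For an abelian variety, Lemma \ref{Le:BA} shows that
$\Perf(\W)$ is generated by its unit and that $R_\W$ is an evenly graded
polynomial ring, and then the assertion is the main theorem of \cite{DS}.

Since $g$ is split, $g^*$ is faithful on perfect complexes. By (T3) we get
a surjection
\[
\varphi\colon\Spec^h(R_\W)\cong\Spc(\Perf(\W))\to\Spc(\Perf(\X)).
\]
We must show that $\varphi$ is constant on the set of primes over a given
$\Fp\in\Spec^h(R_\X)$.

Let $\W_1=\W\times_\X\W$. Let $A,A',A''$ be the even cohomology rings of
$\X,\W,\W_1$. By Lemma \ref{Le:F}(1), $A'$ and $A''$ are finite over $A$,
so their primes over $\Fp$ are homogeneous. The diagram
\begin{equation}\label{Eq:equaliser}
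A\to A'\rightrightarrows A''
\end{equation}
is an equaliser. Indeed, let $E=Rg_*\OO_\W$, with unit $\eta$ and
retraction $r$. Then $R_{\W_1}=H^*(\X,E\otimes E)$, and applying
$r\otimes\id$ to an equation $(\id\otimes\eta)b=(\eta\otimes\id)b$ gives
$b=\eta rb$.

Every homogeneous prime of $A''$ lifts to $\Spc(\Perf(\W_1))$ by (T1).
Hence $\varphi$ takes the same value on its two inverse images in $A'$.
Let $\hat A$ be the completion of $A_\Fp$. The ring $A'\otimes_A\hat A$ is
a product of local rings, indexed by the primes over $\Fp$. Let $e$ be the
idempotent that selects the primes in one fiber of $\varphi$ over $\Fp$.
The two images of $e$ in $A''\otimes_A\hat A$ agree at every maximal
ideal, so they are equal. Since \eqref{Eq:equaliser} stays exact over the
flat $A$-algebra $\hat A$, the idempotent $e\ne0$ lies in the local ring
$\hat A$. Thus $e=1$.
\end{proof}

\subsection{The closed fiber}

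\begin{Lemma}\label{Le:fiber}
Let $\X$ be topologically finite, assume that $k=\Gamma(\X)$ is local with
maximal ideal $\Fm$, and let $i\colon\X_0\to\X$ be the reduced closed
fiber.
\begin{enumerate}
\item The immersion $i$ has property L.
\item Every point of $\Spc(\Perf(\X))$ over $\Fm$ comes from
$\Spc(\Perf(\X_0))$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Cf.\ \cite[\S\S9--10]{Lau2}.

(1) Let $\X'\supsetneq\X_0$ be a reduced closed substack. Choose $t\in\Fm$
that vanishes at no generic point of $\X'$. Since $R_{\X'}$ is noetherian,
Lemmas \ref{Le:lift-nil} and \ref{Le:lift-t} show that the reduced zero
locus of $t$ has property L in $\X'$. Starting from $\X_{\mathrm{red}}$,
we reach $\X_0$ after finitely many such steps.

(2) Let $t_1,\dots,t_n$ generate $\Fm$. Primes coming from $\X[1/t_j]$ do
not lie over $\Fm$. By (T3) it therefore suffices to show that a morphism
$\alpha\colon E\to F$ of perfect complexes is tensor nilpotent if it
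vanishes on $\X_0$ and on every $\X[1/t_j]$.

Choose $N$ with $t_j^N\alpha=0$ for all $j$, and let
$K=\bigotimes_j\cone(t_j^N)$. Then $\alpha^{\otimes n}$ factors through
$E^{\otimes n}\to E^{\otimes n}\otimes K$. The complex $K$ is an iterated
extension of finitely many shifts of sheaves $i_*M$, and
$\alpha\otimes i_*M=0$ by the projection formula. If there are $m$ such
sheaves, then $\alpha^{\otimes m}\otimes K=0$. Hence
$\alpha^{\otimes(m+n)}=0$.
\end{proof}

\begin{Thm}\label{Th:top-finite}
If $\X$ is topologically finite, then $\rho_\X$ is a homeomorphism.
\end{Thm}

\begin{proof}
Consider two points with the same image under $\rho_\X$, lying over a
prime $\Fp$ of $k=\Gamma(\X)$. The functor
$(k\setminus\Fp)^{-1}\Perf(\X)\to\Perf(\X\otimes k_\Fp)$ is fully faithful
by flat base change. By (T3) and (T4) we can therefore assume that $k$ is
local with maximal ideal $\Fp$. The two points lift to
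$\Spc(\Perf(\X_0))$ by Lemma \ref{Le:fiber}(2). The lifts have the same
image in $\Spec^h(R_{\X_0})$ by Lemma \ref{Le:fiber}(1), so they coincide
by Proposition \ref{Pr:residual}.
\end{proof}

\section{Affine morphisms and noetherian approximation}

Let $\mathcal C$ be the class of stacks that are topologically finite over
a finitely generated $\ZZ$-algebra. In this section we show that the
stacks of Theorem \ref{Th:A} are limits of stacks in $\mathcal C$.

\subsection{Proper coverings}

\begin{Lemma}\label{Le:cover}
A stack $\X$ of finite type over $\ZZ$ lies in $\mathcal C$ if there is a
proper surjection $\pi\colon Y\to\X$ with $Y$ affine.
\end{Lemma}

\begin{proof}
It suffices to find a proper surjection $\X'\to\X$ such that
$\X'\in\mathcal C$ and $\Gamma(\X')$ is integral over $\Gamma(\X)$.
Indeed, $\Gamma(\X')$ is then finite over a finitely generated subring $k$
of $\Gamma(\X)$. So $\X'$ is topologically finite over $k$, and so is the
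separated stack $\X$.

First let $\X$ be normal. We can assume that $\X$ is irreducible and $Y$
is integral. The coherent algebra $\pi_*\OO_Y$ is locally free on a dense
open substack, where each $a\in\Gamma(Y)$ has a characteristic polynomial.
Its coefficients are integral over $\OO_\X$, so they lie in $\Gamma(\X)$.
This polynomial kills $a$, and we can take $\X'=Y$.

In general we use noetherian induction. If $\X$ is not reduced, we let
$\X'$ be defined by a nonzero ideal of square zero and apply Lemma
\ref{Le:lift-nil}.

If $\X$ is reduced, let $\X'$ be its normalisation, which lies in
$\mathcal C$ by the first case. Since $|\X'|=\Spec\Gamma(\X')$, the
conductor contains an $\OO_{\X'}$-regular element $t\in\Gamma(\X')$. The
ideal $t\OO_{\X'}$ defines closed substacks $\D'\subseteq\X'$ and
$\D\subsetneq\X$, and
\[
\Gamma(\X)=\Gamma(\X')\times_{\Gamma(\D')}\Gamma(\D).
\]
By this formula and Lemma \ref{Le:lift-t}, every element of $\Gamma(\D)$
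has a power that lifts to $\Gamma(\X)$. By induction $\D\in\mathcal C$, so
$\Gamma(\D')$ is finite over $\Gamma(\D)$. Hence for $a\in\Gamma(\X')$
there is a monic polynomial $f$ over $\Gamma(\X)$ with
$f(a)\in t\Gamma(\X')\subseteq\Gamma(\X)$. Thus $a$ is integral over
$\Gamma(\X)$.
\end{proof}

\subsection{Slices}

We use the slicing technique of Keel and Mori \cite{KM}. \'Etale
neighborhoods are taken to be affine and to have trivial residue field
extension.

\begin{Lemma}\label{Le:slice}
Let $x$ be a closed point of a stack $\X$ of finite type over $\ZZ$.
\begin{enumerate}
\item There is a flat morphism $U\to\X$ of finite type, with $U$ affine,
such that the inverse image of $x$ is a single closed point $u$.
\item Let $\X$ be a stack over a finitely generated ring $k$ such that $x$
is the only point over its image $s\in\Spec k$. After base change to an
\'etale neighborhood of $s$, we can choose $U$ finite over $k$.
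\end{enumerate}
\end{Lemma}

\begin{proof}
Let $U_0\to\X$ be a smooth affine covering. The inverse image $F$ of the
residual gerbe at $x$ is a regular closed subscheme. Choose a closed point
$u\in F$, and functions on $U_0$ that restrict to a regular system of
parameters of $F$ at $u$. Let $U$ be their zero scheme. The fibers of
$U_0\to\X$ over $x$ are flat over $F$, so the functions form a regular
sequence on these fibers at all points over $u$. Hence $U\to\X$ is flat at
$u$ by \cite[11.3.8]{EGA}, and (1) follows by shrinking $U$. In (2), the
morphism $U\to\Spec k$ is quasi-finite at $u$. Over an \'etale
neighborhood of $s$, an open neighborhood of $u$ is therefore finite
\cite[18.12.1]{EGA}.
\end{proof}

\begin{Prop}\label{Pr:affine}
If $\X\in\mathcal C$ and $\X'\to\X$ is affine of finite type, then
$\X'\in\mathcal C$.
\end{Prop}

\begin{proof}
Let $k=\Gamma(\X)$. Lemma \ref{Le:slice}(2) applies at each closed point.
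The resulting morphism $U\to\X$ is flat, and it is proper since $\X$ is
separated. It becomes surjective after shrinking the neighborhood. So
there is a faithfully flat \'etale homomorphism $k\to k'$ such that
$\X\otimes k'$, and hence $\X'\otimes k'$, receives a proper surjection
from an affine scheme. By Lemma \ref{Le:cover}, the ring
$\Gamma(\X')\otimes k'$ is finitely generated, and $\X'\otimes k'$ is
topologically finite over it. Both properties descend.
\end{proof}

\subsection{Approximation}

\begin{Prop}\label{Pr:approx}
Every stack $\X$ as in Theorem \ref{Th:A} has an affine morphism to a
stack in $\mathcal C$.
\end{Prop}

\begin{proof}
In both cases $\X$ is quasi-compact and separated. Write $\X=\lim\X_i$ as
in (S3). In case (a), the covering descends to a proper surjection
$Y_i\to\X_i$ \cite[Appendix B]{Rydh1}. For large $i$ the source is affine
by (S3), and Lemma \ref{Le:cover} applies.

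In case (b), let $\X\to\Spec C$ be a universal homeomorphism. Fix $i$ and
a proper surjection $Y\to\X_i$ from a quasi-projective scheme. The
morphism $\X\to\X_i\otimes C$ is affine and universally closed. So its
schematic image $\Z$ is proper over $C$, and each fiber of $\Z$ has one
point. Write $\Z$ as a filtered intersection of finitely presented closed
substacks $\Z_\mu\subseteq\X_i\otimes C$, and let
$Y_\mu=Y\times_{\X_i}\Z_\mu$. By (S3) we can assume that each $Y_\mu$, and
hence each $\Z_\mu$, is proper over $C$.

Let $E_\mu\subseteq\Spec C$ be the set of points over which $\Z_\mu$ has a
finite fiber. By the proof of Lemma \ref{Le:top-finite}, a fiber is finite
exactly when the geometric fiber is discrete. This holds exactly when the
image of
\[
Y_\mu\times_{\Z_\mu}Y_\mu\to Y_\mu\times_CY_\mu
\]
is open in the corresponding fiber. So $E_\mu$ is constructible by
\cite[\S9.5]{EGA}. The sets $E_\mu$ increase, and they cover $\Spec C$
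because the fibers of $\X_i\otimes C$ are noetherian. By compactness of
the constructible topology, $E_\mu=\Spec C$ for some $\mu$.

This $\Z_\mu$ comes from a closed substack $\Z_0\subseteq\X_i\otimes k$
for a finitely generated subring $k\subseteq C$. For large $k$, the stack
$\Z_0$ is proper, and its fibers are finite by the same constructibility.
The composite $\X\to\Z_\mu\to\Z_0$ is affine.
\end{proof}

\section{Necessity of the hypothesis}

In this section $\X$ is of finite type over $\ZZ$ and satisfies condition
(2) of Theorem \ref{Th:B}. This condition passes to every stack that is
affine and of finite type over $\X$.

A point $x\in|\X|$ defines a prime of $\Perf(\X)$, consisting of the
complexes that vanish at $x$. Its image under $\rho_\X$ is the kernel of
the map from $R_\X$ to a field concentrated in degree zero, so it depends
only on the image of $x$ in $\Spec\Gamma(\X)$. Injectivity of $\rho_\X$
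therefore has the following consequence.
\begin{enumerate}
\item[($*$)] The support of a perfect complex is a union of fibers of
$|\X|\to\Spec\Gamma(\X)$.
\end{enumerate}

\begin{Lemma}\label{Le:closed-point}
Every closed point $x\in|\X|$ has a proper stabiliser and is the only
point in its fiber over $\Spec\Gamma(\X)$.
\end{Lemma}

\begin{proof}
The residual gerbe at $x$ gives a finite morphism $BG\to\X$, where $G$ is
the stabiliser over a finite field $K$. The group $G$ is an extension of
an affine group $\bar G$ by an anti-affine group, and over a finite field
the latter is an abelian variety \cite{Bri1}.

Suppose that $G$ is not proper. Then $\dim\bar G>0$, so $G$ has a
finite-dimensional representation $V$ with an orbit of positive dimension;
take the endomorphisms of a faithful representation of $\bar G$, with left
multiplication. The ring $K[V]$ is not finite over $K[V]^G$. By the graded
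Nakayama lemma, the homogeneous invariants of positive degree have a
common zero other than the origin. But the Koszul complex of the origin is
a perfect complex on $[V/G]$. This contradicts ($*$) for $[V/G]$.

Now let $\pi\colon U\to\X$ be as in Lemma \ref{Le:slice}(1), and let $E$
be a Koszul complex on $U$ with support $\{u\}$. The morphism $\pi$ is
representable and separated, and $\Spec\kappa(u)\to\X$ is proper because
$G$ is. So $R\pi_*E$ is bounded with coherent cohomology. It has finite
Tor dimension by flatness and the projection formula, hence it is perfect.
It is nonzero since $R\Gamma(U,E)\ne0$. So its support is $\{x\}$, and we
apply ($*$).
\end{proof}

\begin{Prop}\label{Pr:converse}
The morphism $f\colon\X\to\Spec\Gamma(\X)$ is a separated universal
homeomorphism.
\end{Prop}

\begin{proof}
It suffices to prove this \'etale locally around each maximal ideal $\Fm$
of $\Gamma(\X)$. If $f^{-1}(\Fm)$ were empty, the Koszul complex on
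finitely many elements of $\Fm$ would vanish. By (T1) this contradicts the
surjectivity of $\rho_\X$. So $f^{-1}(\Fm)$ contains a closed point $x$,
and it equals $\{x\}$ by Lemma \ref{Le:closed-point}.

Finitely many elements of $\Fm$ cut out $\{x\}$. Let $k$ be the subring
they generate, and $s=\Fm\cap k$. We may replace $\Spec k$ by an \'etale
neighborhood of $s$, since this changes $f$ by an \'etale base change.
Thus we can choose $U\to\X$ as in Lemma \ref{Le:slice}(2).

The algebraic space $R=U\times_\X U$ is separated and of finite type over
$k$, and $R_s$ is proper by Lemma \ref{Le:closed-point}. After passing to
a smaller \'etale neighborhood, we have $R=P\sqcup R'$ with $P$ proper
over $k$ and $R'_s=\emptyset$. To see this, choose a compactification
$\bar R$ \cite{CLO}. By Stein factorisation, the open and closed subspace
$R_s\subseteq\bar R_s$ extends \'etale locally to an open and closed
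subspace $P\subseteq\bar R$, and we remove the image of $P\setminus R$
from $\Spec k$.

The unit $U\to R$, the inverse $P\to R$ and the composition
$P\times_UP\to R$ have sources that are proper over $k$. After shrinking
$\Spec k$ again they avoid $R'$. Then $P\rightrightarrows U$ is a proper
flat groupoid. Let $\W=[U/P]$. The morphism $h\colon\W\to\X$ is flat, and
its diagonal pulls back to the open and closed immersion $P\to R$. So $h$
is representable, separated and \'etale.

By Zariski's main theorem \cite[16.5]{LMB}, $\W$ is a schematically dense
open substack of a stack $\X'$ that is finite over $\X$. We have
$\Gamma(\X')\subseteq\Gamma(\W)\subseteq\Gamma(U)$, and $\Gamma(U)$ is
finite over $k$. Hence $\W\to\Spec\Gamma(\X')$ is surjective. A closed
point of $\X'\setminus\W$ would share its fiber with a point of $\W$,
contrary to Lemma \ref{Le:closed-point} for $\X'$. Thus $\W=\X'$, and $h$
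is finite \'etale.

The image $\X_1$ of $h$ is open and closed and contains $x$. The morphism
$U\to\X_1$ is proper and surjective, so $\X_1$ is topologically finite
over $k$. By Lemma \ref{Le:top-finite}, $f$ is a separated universal
homeomorphism over the open and closed subscheme $\Spec\Gamma(\X_1)$.
\end{proof}

\begin{Remark}\label{Re:anti-affine}
The proposition fails for stacks of finite type over $\QQ$. Let $G$ be the
universal vector extension of an elliptic curve over $\QQ$. Then
$R\Gamma(G,\OO_G)=\QQ$; see \cite{Bri2}. As in Lemma \ref{Le:BA}, it
follows that every stack $\X'$ affine over $BG$ has the form
$BG\otimes A$, with $R_{\X'}=A$ and $\Perf(\X')\cong\Perf(A)$. So
$\rho_{\X'}$ is a homeomorphism, although $BG$ is not separated.
\end{Remark}

\section{Main results}

\begin{proof}[Proof of Theorem \ref{Th:A}]
By Proposition \ref{Pr:approx}, $\X'$ is affine over some
$\X_0\in\mathcal C$. The corresponding quasi-coherent algebra is the union
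of its subalgebras of finite type. So $\X'=\lim\X_i$ with affine
transition maps, where $\X_i\in\mathcal C$ by Proposition \ref{Pr:affine}.

We have $\Perf(\X')\cong\colim\Perf(\X_i)$. Indeed, this holds for affine
schemes. Perfect complexes with Tor amplitude in a fixed interval, and
their morphisms, are computed by descent from finitely many levels of a
smooth affine hypercovering of $\X_0$, and finite limits commute with
filtered colimits. It follows that $R_{\X'}=\colim R_{\X_i}$, and that
$\Spc(\Perf(\X'))=\lim\Spc(\Perf(\X_i))$ by \cite[\S8]{Gal}. Thus
$\rho_{\X'}$ is the limit of the maps $\rho_{\X_i}$, which are
homeomorphisms by Theorem \ref{Th:top-finite}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:B}]
The implication (1)$\Rightarrow$(2) is trivial, (2)$\Rightarrow$(3) is
Proposition \ref{Pr:converse}, and (3)$\Rightarrow$(1) is Theorem
\ref{Th:A}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:C}]
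Choose an affine morphism $\X\to\X_0$ with $\X_0\in\mathcal C$. The
morphism $\X\to\X_0\otimes k$ is affine and of finite presentation. It
descends to an affine morphism $\X_1\to\X_0\otimes k_1$ of finite type,
for a finitely generated subring $k_1\subseteq k$. By Proposition
\ref{Pr:affine} we have $\X_1\in\mathcal C$. Hence $\X$ is topologically
finite over the finitely generated $k$-algebra
$\Gamma(\X_1)\otimes_{k_1}k$, and Theorem \ref{Th:F} applies.
\end{proof}

\begin{Cor}\label{Co:global}
Let $f\colon\X\to S$ be a separated universal homeomorphism onto a
quasi-compact and quasi-separated scheme. Then $\Spc(\Perf(\X))$ is
obtained by gluing the spaces $\Spec^h(R_{\X_U})$ for the affine open
subschemes $U\subseteq S$.
\end{Cor}

\begin{proof}
Let $\mathcal T_U$ be the Verdier quotient of $\Perf(\X)$ by the thick
tensor ideal generated by the pull-backs of the perfect complexes on $S$
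that vanish on $U$. Its spectrum is the inverse image of $U$ under
$\Spc(\Perf(\X))\to\Spc(\Perf(S))=|S|$.

Let $j\colon U\to S$ be the inclusion. The complexes on $S$ that vanish on
$U$ are compactly generated by perfect ones \cite{HR1}. So $Rj_*\OO_U$ is
a filtered colimit of perfect complexes $P_\alpha$ under $\OO_S$ such that
each $\OO_S\to P_\alpha$ is an isomorphism on $U$. For
$E,F\in\Perf(\X)$ we obtain
\begin{align*}
\colim\Hom(E,F\otimes f^*P_\alpha)
&=\colim H^0(S,Rf_*(E^\vee\otimes F)\otimes P_\alpha)\\
&=\Hom_{\X_U}(E,F).
\end{align*}
Hence $\mathcal T_U\to\Perf(\X_U)$ is fully faithful. In the sequence
\[
\Spc(\Perf(\X_U))\to\Spc(\mathcal T_U)\to\Spec^h(R_{\X_U})
\]
the first map is surjective by (T3), and the composite is a homeomorphism
by Theorem \ref{Th:A}. So both maps are homeomorphisms, and they are
compatible with shrinking $U$.
\end{proof}

\end{document}
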